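\documentclass[12pt]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}

\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{C}P}
\newcommand{\sm}{\smallsetminus}
\newcommand{\cs}{\mathbin{\#}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Wh}{Wh}
\newcommand{\Homeopi}{\Homeo^{pi}}

\begin{document}

\title{A Perron--Quinn theorem for non-simply connected 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that homotopic homeomorphisms are isotopic for every closed oriented 4-manifold with infinite cyclic fundamental group other than $S^1\times S^3$. With work of Stong and Wang, this classifies their homeomorphisms up to isotopy. More generally, let $M$ be a compact oriented 4-manifold with good fundamental group $\pi$. Suppose that $\pi$ is abelian and the equivariant intersection form takes the value~$1$, or that $M$ has a closed simply connected summand other than $S^4$. Then stably isotopic homeomorphisms of $M$ are isotopic, and the pseudoisotopy-trivial mapping class group is a subquotient of $\Wh_2(\pi)$. No $S^2\times S^2$ summand is needed, and the intersection form may be definite.
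\end{abstract}

\maketitle

\section{Introduction}

Perron and Quinn proved that pseudoisotopic homeomorphisms of a compact simply connected 4-manifold are isotopic \cite{Per86,Qui86,GGHKP}. Surgery theory classifies homeomorphisms up to pseudoisotopy, and their theorem converts this into a computation of the mapping class group \cite{Qui86,OP25}. The surgery half of the argument is available for other good fundamental groups, and Stong and Wang carried it out for $\Z$ \cite{SW00}. An extension of the other half has been missing; see \cite[Section~1.2]{GGHKP}.

What has been found instead is a growing list of counterexamples. Budney and Gabai showed that the mapping class group of $S^1\times D^3$ is infinitely generated \cite{BG25}. Pseudoisotopy fails to imply isotopy for $Y\times I$ when $Y$ is a compact oriented 3-manifold with infinite fundamental group \cite{LXZ26}; see also \cite{GN25}. Using the Dax invariant, Cha found $\Z^\infty$ direct factors in the pseudoisotopy-trivial mapping class groups of many 4-manifolds, including some with fundamental group $\Z$ \cite{Cha26}. In these results the spheres in the manifold intersect very little: either the equivariant intersection form vanishes, or the rank of Wall's self-intersection invariant is assumed to be small.

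In this paper, we show that a single pair of spheres with intersection number one can remove all of these phenomena. As a consequence, the Perron--Quinn theorem holds for a large class of non-simply connected 4-manifolds.

\subsection{Main results}

Unless stated otherwise, 4-manifolds are topological, compact, connected and oriented, and submanifolds are locally flat. Homeomorphisms preserve the orientation, and homeomorphisms and isotopies fix the boundary. As in \cite{Cha26}, $\Homeopi(M)\subset\Homeo(M)$ is the subgroup of homeomorphisms pseudoisotopic to the identity. Let $\lambda\colon\pi_2(M)\times\pi_2(M)\to\Z[\pi_1(M)]$ be the equivariant intersection form.

We call $M$ \emph{admissible} if $\pi_1(M)$ is good in the sense of \cite{FQ90} and one of the following holds.
\begin{enumerate}
\item[(a)] The group $\pi_1(M)$ is abelian, and $\lambda(a,b)=1$ for some $a,b\in\pi_2(M)$.
\item[(b)] $M$ has a closed simply connected connected-sum summand with $b_2>0$.
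\end{enumerate}

\subsubsection{Pseudoisotopy and stable isotopy}

\begin{theoremalpha}\label{thm:A}
If $M$ is admissible, then $\pi_0\Homeopi(M)$ is a subquotient of the second Whitehead group $\Wh_2(\pi_1(M))$. In particular, if $\Wh_2(\pi_1(M))=0$, then pseudoisotopic homeomorphisms of $M$ are isotopic.
\end{theoremalpha}

A homeomorphism $f$ is \emph{stably isotopic to the identity} if it can be isotoped to fix a 4-ball in such a way that $f\cs\id$ is isotopic to the identity on $M\cs n(S^2\times S^2)$ for some~$n$. The next result needs no hypothesis on $\Wh_2$.

\begin{theoremalpha}\label{thm:B}
If $M$ is admissible, then every homeomorphism of $M$ which is stably isotopic to the identity is isotopic to the identity.
\end{theoremalpha}

\subsubsection{Infinite cyclic fundamental group}

\begin{corollaryalpha}\label{cor:C}
Let $M$ be a closed 4-manifold with $\pi_1(M)\cong\Z$ which is not homeomorphic to $S^1\times S^3$. Then homotopic homeomorphisms of $M$ are isotopic. If the intersection form is even, the isotopy class of a homeomorphism is determined by its action on $\pi_1(M)$, on $\pi_2(M)$ and on the spin structures. If it is odd, the isotopy class is determined by the action on $\pi_1(M)$ and $\pi_2(M)$ and the $\Z_2$-valued invariant of Stong and Wang.
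\end{corollaryalpha}

For example, the mapping class group of $(S^1\times S^3)\cs\CP^2$ is finite. We are not aware of a closed non-simply connected 4-manifold whose homeomorphisms have been classified up to isotopy in the literature.

\subsubsection{Blow-ups and complex surfaces}

\begin{corollaryalpha}\label{cor:D}
Pseudoisotopy implies isotopy for the following 4-manifolds:
\begin{enumerate}
\item $M\cs\pm\CP^2$, where $M$ is any 4-manifold whose fundamental group is poly-$\Z$ or $\Z_2$;
\item Enriques surfaces, and Dolgachev surfaces $D_{p,q}$ with $\gcd(p,q)=2$.
\end{enumerate}
\end{corollaryalpha}

Thus, for the manifolds with fundamental group $\Z$ in \cite[Theorem~D]{Cha26}, one blow-up changes $\pi_0\Homeopi$ from a group of infinite rank to the trivial group. These manifolds also show that Theorem~\ref{thm:A} needs some hypothesis on~$\lambda$.

Our results concern the homeomorphism at the top of a pseudoisotopy. The pseudoisotopy itself can be nontrivial \cite{GN25}. We do not determine which subquotient of $\Wh_2$ occurs. We also do not know whether ``abelian'' can be omitted from~(a); it is used only in the algebra of Proposition~\ref{prop:algebra}.

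\subsubsection{Method}

Following Quinn \cite{Qui86}, we encode a homeomorphism by two systems of Whitney disks for the same spheres. We interpolate between the two systems, as in the factorization method of \cite{Gab22,GGHKP}. There are three main steps.

First, we show that homeomorphisms arising from null-homotopic loops of circles are trivial when $\lambda$ takes the value~$1$. These homeomorphisms were studied in \cite{BG19,Gay21,Kos24}, and our argument uses a commutator formula of the kind found by Kosanovi\'c and Teichner \cite{KT24}. Second, we use the $s$-cobordism theorem to produce a dual sphere which turns a pair of Whitney disks into a loop of circles. It follows that the homeomorphism depends only on a homotopy invariant~$\theta$. This invariant is a version of the second Hatcher--Wagoner obstruction \cite{HW73,HQ74,Sin21}. Third, two explicit loops of diffeomorphisms give enough relations to show that every value of $\theta$ yields the trivial mapping class.

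\subsection{Organization of the paper}

Section~\ref{sec:whitney} sets up Whitney systems. Section~\ref{sec:circles} treats loops of circles. In Sections~\ref{sec:one} and~\ref{sec:formula}, we express the mapping class defined by two Whitney systems in terms of~$\theta$, and in Section~\ref{sec:vanishing} we show that it is trivial. The main results are deduced in Section~\ref{sec:proofs}.

\section{Whitney systems}\label{sec:whitney}

Throughout the paper, $\pi=\pi_1(M)$ is good. We write $\Lambda=\Z[\pi]$, $H=\pi_2(M)$ and $\Gamma=\pi_0\Homeo(M)$, and $\nu$ denotes a regular neighborhood. Our convention is $\lambda(gx,hy)=g\lambda(x,y)h^{-1}$. A class $c\in H$ is \emph{even} or \emph{odd} according to $w_2(c)$, and \emph{unimodular} if $\lambda(c,b)=1$ for some $b\in H$.

We use topological transversality and normal bundles freely \cite[Chapter~9]{FQ90}. A smooth structure on a compact codimension zero submanifold extends over the complement of a finite set \cite[Section~8.2]{FQ90}, and smooth constructions are understood to take place in such a complement. By the Alexander trick, a homeomorphism supported in disjoint 4-balls is isotopic to the identity.

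\subsection{Cancellation homeomorphisms}\label{subsec:cancel}

If $A$ is a disjoint union of framed spheres in a 4-manifold $X$, let $X_A$ be the result of surgery on~$A$. An isotopy from $A$ to $A'$ induces a homeomorphism $X_A\to X_{A'}$. If $A$ and $B$ are geometrically dual systems of framed spheres, then both surgeries turn $\nu(A\cup B)$ into 4-balls. So the identity of its complement extends to a \emph{cancellation homeomorphism} $X_B\to X_A$, which is unique up to isotopy.

A \emph{sphere pair} $(X,A,B)$ consists of $X=M\cs n(S^2\times S^2)$, the union $B$ of the spheres $B_i=*\times S^2$, and a union $A$ of disjoint framed spheres $A_1,\dots,A_n$ transverse to~$B$. The spheres have orientations and whiskers, and we require $\lambda(A_i,B_j)=\delta_{ij}$. We identify $X_B$ with $M$, and $H$ with the orthogonal complement of $A\cup B$ in $\pi_2(X)$.

A \emph{Whitney system} $V$ is a set of disjoint framed embedded Whitney disks, with interiors disjoint from $A\cup B$, which pair all points of $A\cap B$ except one point of each $A_i\cap B_i$. The boundary of each disk consists of an \emph{$A$-arc} and a \emph{$B$-arc}. A disk has \emph{label} $(i,j,g)$ if it pairs points of $A_i\cap B_j$ with group element~$g$. Whitney moves along $V$ carry $A$ to a geometric dual $A_V$ of~$B$. Define
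\[
h_V\colon X_B\to X_{A_V}\to X_A
\]
by cancellation followed by the reverse of this isotopy. Equivalently, we may move $B$ to a geometric dual $B_V$ of $A$ and use $X_B\to X_{B_V}\to X_A$. The map $h_V$ is the identity outside $\nu(A\cup B\cup V)$. Its isotopy class is unchanged when $V$ is moved by an ambient isotopy preserving $A$ and~$B$. For two Whitney systems, define
\[
f(V,W)=h_W^{-1}h_V\in\Gamma.
\]

A loop $\{A_t\}$ of embeddings based at a geometric dual of $B$ has a \emph{monodromy} $X_B\to X_{A_0}\to X_{A_1}\to X_B$. A smooth loop can be deformed so that, up to ambient isotopy preserving $B$, it consists of finger moves followed by Whitney moves; see \cite[Section~4.1]{Qui86} and \cite[Section~2]{GGHKP}. Its monodromy is then $f(V,W)$, where $V$ undoes the finger moves and $W$ guides the Whitney moves.

A single Whitney system $V$ has a \emph{standard form}. Indeed, $A$ is obtained from $A_V$ by finger moves along arcs, $V$ consists of the disks undoing them, and homotopic arcs are isotopic. Thus $(X,A,B,V)$ is determined by $n$ and the labels, up to a homeomorphism whose induced map on $M$ is isotopic to the identity rel the basepoint.

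Let $U(V)$ be the smooth manifold obtained by adding neighborhoods of the finger arcs to $\nu(A_V\cup B)$. It contains $A\cup B\cup V$, and a parallel copy $A^*$ of $A_V$ which is geometrically dual to $B$ and disjoint from $A\cup V$. The components of $U(V)_B\cong U(V)_{A^*}$ are 1-handlebodies, and $A$ bounds disjoint smooth 3-balls in $U(V)_{A^*}$. Likewise, $\nu(A\cup B\cup V)_B$ is a union of 1-handlebodies. So the complement of $A\cup B\cup V$ has fundamental group $\pi$, and every class in $H$ is represented outside $U(V)$. In particular, $f(V,W)$ acts trivially on $\pi$ and~$H$.

\subsection{Constructing Whitney disks}

Let $D$ and $D'$ be Whitney disks with the same arcs. Let $s(D,D')\in\Z$ be the number of times $D'$ winds around $A$ relative to $D$ along the $A$-arc. Define $t(D,D')\in\Z$ in the same way using $B$. Let $c(D,D')\in H$ be the projection of the class of the sphere $D\cup D'$, based by the whisker of~$A$. The triple $(s,t,c)$ is additive for three disks $D$, $D'$, $D''$. A boundary twist changes the framing by one and a cusp changes it by two \cite[Section~1.3]{FQ90}. Hence, if $D$ is framed, an immersed disk $D'$ can be framed by adding cusps if and only if
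\begin{equation}\label{eq:parity}
s+t\equiv w_2(c)\pmod 2.
\end{equation}

We will use the following form of the \emph{Norman trick}. Suppose that framed immersed Whitney disks have disjoint embedded arcs, and that their interiors miss $A\cup A^*$ but may meet $B$ and each other. Push every double point off a $B$-arc, and remove every interior intersection with $B$ by tubing along $B$ into a parallel copy of~$A^*$. The new disks are framed, embedded, mutually disjoint and disjoint from~$A^*$. They agree with the old ones near the boundary, and $c$ is unchanged.

When there is no embedded dual, we use the disk embedding theorem.

\begin{lemma}\label{lem:DET}
Let $C\subset X$ be the exterior of the union of $A\cup B$ and some Whitney disks, which may meet each other. Suppose that $\pi_1(C)\to\pi$ is an isomorphism and that each meridian of $B$ bounds a framed immersed disk in~$C$. Let $\gamma_1,\dots,\gamma_k\subset\partial C$ be disjoint Whitney circles which are null-homotopic in~$X$. Suppose that each has a corner which belongs to no other $\gamma_r$ and to none of the removed disks. Then, after twisting around $B$, the $\gamma_r$ bound disjoint framed embedded Whitney disks in~$C$.
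\end{lemma}

\begin{proof}
Each $\gamma_r$ bounds an immersed disk in~$C$. If its framing is off by an odd number, make a boundary twist around $B$ and remove the new intersection using a framed meridional disk. Then correct the framing by cusps.

The Clifford tori at the chosen corners lie in $\partial C$ and lift to the universal cover. They define classes in $\pi_2(C)$ algebraically dual to the disks. Since they come from the boundary, $\lambda$ vanishes on them. Since $C$ is oriented, they are therefore represented by framed spheres with vanishing self-intersection numbers. Over a good group, immersed disks with such duals can be replaced by disjoint embedded disks with the same framed boundaries \cite[Theorem~5.1A]{FQ90}, \cite{DET}.
\end{proof}

\begin{lemma}\label{lem:realize}
Let $D$ be a disk of a Whitney system $V$, and let $(s,t,c)$ satisfy~\eqref{eq:parity}. Then $D$ can be replaced in $V$ by a disk $D'$ with the same arcs such that $(D,D')$ has invariants $(s,t,c)$.
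\end{lemma}

\begin{proof}
If $s=0$, make $t$ boundary twists around $B$, tube into a sphere representing $c$ outside $U(V)$, add cusps, and apply the Norman trick. In general, first apply Lemma~\ref{lem:DET} in the exterior of $A\cup B$ and the other disks of~$V$, where $A^*$ provides the meridional disks. This gives the required $s$, and reduces us to the first case.
\end{proof}

\begin{lemma}\label{lem:negligible}
Let $D\in V$ and $D'\in W$ have the same arcs. Suppose $s(D,D')=0$ and $c(D,D')$ is unimodular. Then, after an isotopy of $W$, the exterior $C$ of $A\cup B\cup D\cup D'$ has fundamental group $\pi$, and each meridian of $B$ bounds a framed immersed disk in~$C$.
\end{lemma}

\begin{proof}
Make $D$ and $D'$ transverse, with disjoint boundaries on $\partial\nu(A\cup B)$. Let $m$ and $m'$ be their meridians. The kernel $K$ of $\pi_1(C)\to\pi$ is normally generated by $m$, and also by~$m'$. Since $c(D,D')$ is unimodular, some sphere outside $U(V)$ has equivariant intersection number $1$ with~$D'$. Thus $K/[K,K]=H_1(C;\Lambda)=0$. It follows that $m'$ is a product of conjugates of finitely many commutators $[m,wm'w^{-1}]^{\pm1}$. Finger moves of $D'$ across $D$ kill these commutators, and hence kill~$K$.

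Since $s=0$, the sphere $D\cup D'$ can be homotoped off~$A$. The sphere $A_j^*\subset U(V)$ is homotopic to $A_j$ and misses $D$, so it meets $D'$ in an even number of points. Remove them using copies of one immersed disk in $C$ bounded by~$m'$. The resulting sphere is even, so it gives a framed meridional disk for~$B_j$.
\end{proof}

\section{Loops of circles}\label{sec:circles}

From now on, we assume that $\lambda(a,b)=1$ for some $a,b\in H$. This holds when $M$ is admissible. Since $H=\Lambda a\oplus b^\perp$, the unimodular elements generate $H$ as an abelian group.

Let $M'=M\cs n(S^1\times S^3)$, and let $L=\bigsqcup L_i$ be the framed link formed by the circles $S^1\times *$. We use a smooth structure in which $L$ and the spheres $\Sigma_i=*\times S^3$ are smooth. Surgery on $L$ gives $M$, so a loop of framed embeddings of $L$ has a monodromy in~$\Gamma$.

\begin{proposition}\label{prop:circles}
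If a smooth loop of framed embeddings of $L$ is null-homotopic as a loop of maps $L\to M'$, then its monodromy is trivial.
\end{proposition}

\begin{proof}
Let $\mathcal D$ be the group of diffeomorphisms of $M'$ fixing $L$ pointwise, modulo isotopies fixing~$L$. Isotopy extension sends loops of embeddings of $L$ to~$\mathcal D$. Let $\mathcal D_0$ be the kernel of the change of framing $\mathcal D\to(\Z_2)^n$. Surgery gives a homomorphism $\rho\colon\mathcal D_0\to\Gamma$. It does not matter how a diffeomorphism is straightened near $L$, because the spheres created by the surgery lie in 4-balls.

Given an immersed sphere and a whisker joining it to $L$, carry a short subarc of $L$ along the whisker, sweep it over the sphere, and bring it back. We call this loop a \emph{swing}. A \emph{grasper} is a swing around a meridian sphere of~$L$. Up to inversion, it is determined by the homotopy class of a guiding arc from $L$ to~$L$. Graspers commute, since their supports can be made disjoint. A generic null-homotopy of our loop consists of embeddings, except for finitely many maps with one double point. So the loop is a product of graspers. It suffices to show that each grasper lies in $\mathcal D_0$ and is killed by~$\rho$.

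Let $w$ be a guiding arc from $x\in L$ to $y\in L$. Represent $a$ and $b$ by transverse immersed spheres disjoint from $L$ and the~$\Sigma_i$. Let $u$ be the swing of a subarc at $x$ around $a$, along a whisker $w_0$ which misses the~$\Sigma_i$. Let $v$ be the swing of a subarc at $y$ around $b$, along $w^{-1}w_0$. Performing $u$ and $v$ with independent time parameters gives a square of maps whose boundary is $[u,v]$. Its double points correspond to the points of $a\cap b$. So $[u,v]$ is a product of graspers, whose signs and guiding arcs are given by the signs and group elements of these points; compare \cite{KT24}. Since $\lambda(a,b)=1$, all but one cancel in pairs, and $[u,v]$ is the grasper along $w$ or its inverse.

Let $\tau_i\in\mathcal D$ be the Dehn twist along $\Sigma_i$, defined by rotations fixing a great circle. We let $L_i$ and the whiskers cross $\Sigma_i$ along the fixed set. Then $\tau_i$ changes the framing of $L_i$ only. It changes a swing only by twisting the band along its whisker, and this twist can be undone because $\pi_1(S^2)=0$. So the $\tau_i$ commute with $u$, with $v$ and with each other. Multiply $u$ and $v$ by suitable $\tau_i$ to obtain $u',v'\in\mathcal D_0$. Then $[u,v]=[u',v']$.

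It remains to show $\rho(u')=1$. Cutting $M'$ along the $\Sigma_i$ and capping with balls gives a copy of $M$, on which $u$ is isotopic to the identity. We may assume that $u$ preserves $P=\nu(L\cup\bigcup\Sigma_i)$, which contains the supports of the~$\tau_i$. Both this copy of $M$ and the result of surgery on $L$ are obtained from $M'\sm P$ by attaching 4-balls. So $\rho(u')$ agrees outside these balls with a homeomorphism isotopic to the identity.
\end{proof}

Two Whitney systems give a loop of circles when they miss a common dual of~$B$.

\begin{lemma}\label{lem:annulus}
Let $V$ and $W$ be Whitney systems with the same unpaired points. Let $A^*$ be a system of framed spheres geometrically dual to $B$ and disjoint from $A\cup V\cup W$. Suppose that all of these are smooth in a smooth submanifold $U\subset X$, and that $A$ bounds disjoint smooth 3-balls in~$U_{A^*}$. Puncture $B_V$ and $B_W$ along $A\cup A^*$ to obtain two systems of annuli. If they are homotopic rel boundary in $X_{A\cup A^*}$, then $f(V,W)=1$.
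\end{lemma}

\begin{proof}
The isotopies from $B$ to $B_V$ and $B_W$ fix $A^*$, so they commute with cancellation against~$A^*$. Hence it suffices to compare the composite of cancellations
\[
k_V\colon X_{A^*}\to X_{B_V}\to X_A
\]
with the analogous map~$k_W$. Let $L$ and $L^*$ be the framed links in $M'=X_{A\cup A^*}$ created by the surgeries on $A$ and~$A^*$. Surgery on $L$ gives $X_{A^*}\cong M$, and surgery on $L^*$ gives~$X_A$. The 3-balls show that $(M',L)$ is the pair considered above.

The annuli in $B_V$ define an isotopy from $L$ to~$L^*$. It respects the framings because $B_V$ is framed, so it induces a homeomorphism $X_{A^*}\to X_A$. This map and $k_V$ are both the identity outside $\nu(A\cup B_V\cup A^*)$. After surgery on $A^*$, that set is a tubular neighborhood of $A$, which lies in disjoint 4-balls. So the two maps are isotopic. The same holds for~$W$. Thus $k_W^{-1}k_V$ is the monodromy of the loop which goes out along one system of annuli and returns along the other. Proposition~\ref{prop:circles} applies.
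\end{proof}

\begin{corollary}\label{cor:handlebody}
In the setting of Lemma~\ref{lem:annulus}, suppose that the components of $U_{A^*}$ are 1-handlebodies, and that in each $B_i$ some arc missing $V\cup W$ joins the unpaired point to $A^*$. Then $f(V,W)=1$.
\end{corollary}

\begin{proof}
The annuli agree along these arcs, so they differ by elements of $\pi_2(U_{A\cup A^*})$. This group vanishes, since each component is a connected sum of a 1-handlebody and copies of $S^1\times S^3$.
\end{proof}

\section{Whitney systems with one disk}\label{sec:one}

In this section, we study $f(V,W)$ when $V$ and $W$ are single disks. The difficulty is that $W$ usually meets the sphere $A^*\subset U(V)$. We will find another dual sphere by the $s$-cobordism theorem.

\subsection{Finding a dual sphere}

\begin{lemma}\label{lem:collar}
Let $C$ be a 4-manifold with good fundamental group, and let $Y$ be a component of~$\partial C$. Let $D=(Y\times I)\cup h^2\cup h^3$, where a 2-handle and a 3-handle are attached on the side of $Y\times1$. Suppose that the attaching circle of $h^2$ is null-homotopic in~$C$. Suppose also that the attaching sphere of $h^3$ meets the belt circle of $h^2$ in three points, with intersection number $1$ over $\Z[\pi_1(C)]$. Then the identity $Y\times0\to Y$ extends to an embedding $D\to C$.
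\end{lemma}

\begin{proof}
Let $C^+=C\cup_YD$. The inclusion $C\to C^+$ is a simple homotopy equivalence. View $C^+\times I$ as a cobordism rel boundary from $C$ to $C'=C^+\cup\overline D$, where $\overline D$ is $D$ turned upside down. Thus $C'$ is obtained from $C^+$ by attaching a 1-handle, and then a 2-handle along the belt circle of~$h^2$.

Let $m$ be the loop formed by the core of the 1-handle and the cocore of~$h^3$. The belt circle is null-homotopic in $C^+$ and passes over the 1-handle three times. So its class in $\pi_1(C)*\langle m\rangle$ is a product of three factors $u_rm^{\epsilon_r}u_r^{-1}$, with $u_r\in\pi_1(C)$ and $\epsilon_r=\pm1$. By hypothesis, $\sum\epsilon_ru_r$ is a group element up to sign. Hence two of the factors are mutually inverse. They are cyclically adjacent, so the class is conjugate to~$m^{\pm1}$.

It follows that $\pi_1(C')\to\pi_1(C^+)$ is an isomorphism. By duality, $C^+\times I$ is an $s$-cobordism. Since the group is good, $C\cong C'$ rel boundary \cite[Theorem~7.1A]{FQ90}. The image of $\overline D$ is the required copy of~$D$.
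\end{proof}

Now let $n=1$, and let $V$ be a Whitney system with one disk, whose arcs are $\alpha\subset A$ and $\beta\subset B$. Write
\[
N=\nu(A\cup B)=(B\times D^2)\cup(A^\circ\times D^2).
\]
Here $A^\circ$ is a pair of pants, and $\partial A^\circ\times D^2$ is identified with $\bigsqcup d_p\times S^1$, where the $d_p\subset B$ are small disks about the three points $p\in A\cap B$. Choose coordinates so that the boundary $\gamma_0\subset\partial N$ of $V$ consists of $\alpha\times\{1\}$ and an arc in $\beta\times S^1$. Let $\gamma_t$ be obtained by adding $t$ twists to the latter arc in $\beta\times S^1$. Every disk $W$ with the same arcs and with $s(V,W)=0$ can be isotoped to have boundary $\gamma_t$, where $t=t(V,W)$.

Choose another small disk $d\subset B$ missing~$\beta$. Join the point $-1$ of each $\partial d_p$ to $\partial d$ by disjoint arcs $\delta_p$ missing~$\beta$. Attach a 2-handle $h^2$ to $N$ along $d\times S^1$ with the product framing. The planar surface
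\[
(A^\circ\times\{-1\})\cup\bigcup_p(\delta_p\times S^1)
\]
and three parallel copies of the core of $h^2$ form a sphere. Attach a 3-handle $h^3$ along it, and let $J=N\cup h^2\cup h^3$. This is an abstract smooth manifold, and the attaching regions miss all the~$\gamma_t$.

\begin{lemma}\label{lem:J}
\leavevmode
\begin{enumerate}
\item $J_B$ is a 1-handlebody, each $\gamma_t$ has a geometrically dual sphere in $\partial J$, and $J_B\cup\nu V\cong S^1\times D^3$.
\item The core of $h^2$ and a normal disk of $B$ form a framed sphere $A^*$, geometrically dual to $B$ and disjoint from~$A$. The sphere $A$ bounds a smooth 3-ball in $J_{A^*}$, and $\pi_2(J_{A\cup A^*})=0$.
\item The inclusion of $N$ extends to an embedding $J\to X$ for which $h^2\cup h^3$ misses~$V$. If $s(V,W)=0$ and $c(V,W)$ is unimodular, then after an isotopy of $W$ there is such an embedding for which $h^2\cup h^3$ misses $V\cup W$.
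\end{enumerate}
\end{lemma}

\begin{proof}
(1) The manifold $N_B$ is obtained from $D^3\times S^1$ by attaching $A^\circ\times D^2$. The latter consists of two 1-handles, one with core $\alpha$, and a 2-handle. The union of $D^3\times S^1$ and $h^2$ is a 4-ball. The handle $h^3$ cancels the 2-handle of $A^\circ\times D^2$, away from~$\gamma_t$. This leaves a 1-handlebody of genus two, and $\gamma_t$ passes once over the handle with core~$\alpha$.

(2) The union of $A\times[-1,0]\subset A\times D^2$, the cylinders $\delta_p\times D^2$ and the core of $h^3$ is a 3-sphere with four balls removed. Its boundary consists of $A$ and three parallel copies of~$A^*$. The copies bound disjoint balls after surgery on $A^*$, and so $A$ bounds a ball. Since $J_{A^*}\cong J_B$, we have $J_{A\cup A^*}\cong J_B\cs(S^1\times S^3)$, which has trivial~$\pi_2$.

(3) Apply Lemma~\ref{lem:collar} to the exterior of $A\cup B\cup V$, or to the exterior of $A\cup B\cup V\cup W$ given by Lemma~\ref{lem:negligible}. In both cases the fundamental group is~$\pi$. The three intersections of the handles have the signs and group elements of the three points of $A\cap B$, and $\lambda(A,B)=1$.
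\end{proof}

\subsection{The homomorphisms $\Theta_g$}

If $n=1$ and two single disks pair the same points, we may assume that they have the same arcs, since $A$ and $B$ are spheres with three marked points.

\begin{proposition}\label{prop:Theta}
For each $g\in\pi$, there is a homomorphism $\Theta_g\colon\Z_2\oplus H\to\Gamma$ such that
\[
f(V,W)=\Theta_g\bigl(t(V,W),c(V,W)\bigr)
\]
whenever $n=1$ and $V$, $W$ are single disks with label $(1,1,g)$ and the same arcs. The images of the $\Theta_g$ commute with each other, and
\begin{equation}\label{eq:conj}
\Theta_{kgk^{-1}}(\epsilon,kc)=\Theta_g(\epsilon,c)\quad\text{for all }k\in\pi.
\end{equation}
\end{proposition}

\begin{proof}
Fix $V$ and an embedding $e\colon J\to X$ as in the first part of Lemma~\ref{lem:J}(3). Let $Z$ be the exterior of~$e(J)$. Call a Whitney disk \emph{exterior} if it is a disk in $Z$ bounded by some~$\gamma_t$. Thus $V$ is exterior.

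Since $Z$ is the exterior of a 1-handlebody in $M$, we have $\pi_1(Z)=\pi$. Also, $\pi_2(Z)\to H$ is onto, with kernel generated by spheres in~$\partial J$. So every element of
\[
G=\{(t,c)\in\Z\oplus H\mid t\equiv w_2(c)\}
\]
is realized, relative to $V$, by a framed immersed disk in~$Z$. Tubing its double points into the dual sphere of Lemma~\ref{lem:J}(1) gives an exterior disk with the same invariants.

\smallskip
\emph{Step 1: if exterior disks $W$ and $W'$ have the same $(t,c)$, then $f(W,W')=1$.}
The sphere $W\cup W'$ lies in the kernel of $\pi_2(Z)\to H$. By Lemma~\ref{lem:J}(2), it is null-homotopic in $X_{A\cup A^*}$. The annuli in $B_W$ and $B_{W'}$ differ by two parallel copies of this sphere, so they are homotopic rel boundary. Make $W$ and $W'$ transverse, and apply Lemma~\ref{lem:annulus} with $U=e(J)\cup\nu(W\cup W')$.

\smallskip
\emph{Step 2: if $s=0$ and $c$ is unimodular, then $f(V,W)$ depends only on $g$, $t$ and~$c$.}
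Let $e'$ be an embedding of $J$ whose handles miss $V\cup W$. Then $e$ and $e'$ give two embeddings of $J_B\cup\nu V\cong S^1\times D^3$ in~$M$. They agree on $N_B\cup\nu V$, and hence near a circle generating the fundamental group. Shrink $S^1\times D^3$ into a neighborhood of this circle. Isotopy extension gives a homeomorphism $\psi$ of $M$, isotopic to the identity rel the circle, which carries the second embedding to the first.

Since $\psi$ fixes $N_B\cup\nu V$, it also defines a homeomorphism of $X$ fixing $A\cup B\cup V$. The disk $\psi(W)$ is exterior and has the same invariants as~$W$. Moreover,
\[
f(V,\psi(W))=\psi f(V,W)\psi^{-1}=f(V,W).
\]
By Step~1, this element depends only on $(t,c)$ and $(X,A,B,V)$. By the standard form, it depends only on $(t,c)$ and~$g$. Denote it by $\phi(t,c)$.

\smallskip
\emph{Step 3: the case $s=0$.}
The pairs with unimodular $c$ form a symmetric generating set of~$G$. Given such pairs $\xi_1,\dots,\xi_r$, choose exterior disks $V=W_0,\dots,W_r$ realizing the partial sums. By Step~2 applied to consecutive disks,
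\[
f(V,W_r)=\phi(\xi_r)\cdots\phi(\xi_1).
\]
If $\sum\xi_j=0$, this is trivial by Step~1. So $\phi$ extends to a homomorphism $G\to\Gamma$. For any $W$ with $s(V,W)=0$, we can choose the chain so that $c(W_r,W)$ is unimodular. It follows that $f(V,W)=\phi(t,c)$.

\smallskip
\emph{Step 4: the general case.}
By Step~3, $f(W,W')=1$ whenever the invariants of $(W,W')$ vanish. So $f(V,W)$ depends only on $(s,t,c)$ and~$g$. By Lemma~\ref{lem:realize} and additivity, it defines a homomorphism on the group of triples satisfying~\eqref{eq:parity}. The triple $(0,2,0)$ is realized by the Norman trick inside $U(V)$, so it maps to $1$ by Corollary~\ref{cor:handlebody}. Exchanging $A$ and $B$, we see that $(2,0,0)$ also maps to~$1$. These two triples generate the kernel of the surjection $(s,t,c)\mapsto(t\bmod2,c)$. This defines~$\Theta_g$.

Changing both whiskers by $k$ gives~\eqref{eq:conj}. A homeomorphism of $M$ acting trivially on $\pi$ and $H$ carries $(X,A,B,V,W)$ to a configuration with the same label and invariants, so it commutes with the image of~$\Theta_g$. This applies to all elements $f(V,W)$.
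\end{proof}

\begin{lemma}\label{lem:trivial-labels}
Let $V$ and $W$ be single disks whose label is $(i,i,1)$, or $(i,j,g)$ with $i\ne j$. Then $f(V,W)=1$. In particular, $\Theta_1$ is trivial.
\end{lemma}

\begin{proof}
First cancel the pairs of spheres which are not involved. Suppose $i\ne j$. Then $h_V$ is the composite
\[
X_{B_i\cup B_j}\to X_{B_i\cup A_j}\to X_{A_i\cup A_j}
\]
of two cancellations, because the Whitney move of $A_i$ takes place away from $B_i\cup A_j$. This does not depend on~$V$.

Now let $n=1$ and $g=1$. There are two possible pairings of the three points of $A\cap B$. By the standard form, $A\cup B\cup V$ lies in $D^4\cs(S^2\times S^2)$ for a ball $D^4\subset M$. Apply Lemmas~\ref{lem:DET} and~\ref{lem:realize} with $D^4$ in place of~$M$. They give a disk for the other pairing, and a disk with invariants $(1,1,0)$. The resulting homeomorphisms are supported in the ball. Therefore it suffices to treat disks $V$, $W$ with the same arcs, with $s=0$ and with $c$ unimodular.

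By Lemmas~\ref{lem:negligible} and~\ref{lem:DET}, there is a disk $V'$ for the other pairing which is disjoint from $V\cup W$ outside~$N$. Then $f(V,V')$ is supported in $N_B\cup\nu V\cup\nu V'$. This manifold is $S^1\times D^3$ with a 2-handle attached along a generator of $\pi_1$, so it is contractible. A compact contractible 4-manifold has trivial mapping class group \cite{Per86,Qui86,OP25}. So $f(V,V')=1$, and similarly $f(V',W)=1$.
\end{proof}

\section{A formula for $f(V,W)$}\label{sec:formula}

Let $\mathcal K\subset\Gamma$ be the abelian subgroup generated by the images of the~$\Theta_g$. We write it additively.

Let $F$ be a homotopy of $A$ whose two ends are geometrically dual to~$B$. Lift its $i$th component to a map $S^2\times I\to\widetilde X$, transverse to the lifts of~$B$. For $g\ne1$, the preimage of $g\widetilde B_i$ is a framed link $L_{i,g}$ in the interior of $S^2\times I$. Let $l_{i,g}$ be its total self-linking number. Subtract, from the image of a Seifert surface for $L_{i,g}$, a 2-chain in $g\widetilde B_i$ with the same boundary. This gives a class in $H_2(\widetilde X)$ which is well defined modulo $A_i$ and~$gB_i$. Let $c_{i,g}$ be its projection to~$H$. Define
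\[
\theta_{i,g}(F)=(l_{i,g}\bmod2,\ c_{i,g}),\qquad
\Theta(F)=\sum_i\sum_{g\ne1}\Theta_g\bigl(\theta_{i,g}(F)\bigr)\in\mathcal K.
\]
A homotopy of $F$ rel ends gives framed cobordisms of the links, so it does not change $\theta=(\theta_{i,g})$. Also, $\theta$ is additive under concatenation. We write $\theta(V,W)$ and $\Theta(V,W)$ for the values on the isotopy $A_V\to A\to A_W$.

Suppose that $V$ and $W$ are single disks with the same arcs and label $(i,i,g)$. Then $L_{i,g}$ is an unknotted circle. Its framing records the relative winding of the disks around $B$, and its spanning disk sweeps out $V\cup W$. With orientations chosen accordingly, $\theta_{i,g}(V,W)=(t\bmod 2,c)$.

\begin{theorem}\label{thm:formula}
For any two Whitney systems of any sphere pair, $f(V,W)=\Theta(V,W)$.
\end{theorem}

\begin{proof}
Write $V\sim W$ if the formula holds. This is an equivalence relation. We use induction on the number $k$ of disks. For $k\le1$, the result follows from Proposition~\ref{prop:Theta} and Lemma~\ref{lem:trivial-labels}. Let $k\ge2$. If two systems share a disk, then they are equivalent: perform the Whitney move on that disk and use the induction hypothesis. We now modify $V$ within its equivalence class.

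\smallskip
\emph{Step 1: we may assume that $V$ and $W$ pair the same points.}
Two pairings are related by moves of two kinds. The first exchanges an unpaired point with the positive corner of a disk labeled $(i,i,1)$. By Lemma~\ref{lem:DET}, it can be realized without changing the other disks.

The second exchanges the positive corners of two disks with the same label. By the standard form, we may assume that these disks arise as follows. Start with a system of $k-1$ disks containing a disk $D$, and perform a finger move along an arc in $D$ from its $A$-arc to its $B$-arc. The two disks of $V$ are a push-off of $D$ and the disk undoing this finger move. Replacing them by the two halves into which $D$ is split gives a system $V'$ with the other pairing.

This takes place in a 4-ball $\nu D$ which misses the dual $A^*$ of the smaller system and meets $B$ in a disk. So $f(V,V')=1$ by Corollary~\ref{cor:handlebody}. Since $\pi_3(D^4,D^4\sm D^2)=0$, the part of the homotopy $A_V\to A\to A_{V'}$ in this ball can be deformed off~$B$. So $\theta(V,V')=0$, and $V\sim V'$.

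\smallskip
\emph{Step 2: we may assume that $V$ and $W$ have the same arcs.}
Let $\alpha_r$ and $\alpha_r'$ be the $A$-arcs of corresponding disks $V_r$ and~$W_r$. After spiraling the ends of $\alpha_r'$ by an ambient isotopy, it is isotopic to $\alpha_r$ in the sphere containing it, rel neighborhoods of the endpoints. This isotopy may cross other arcs and other points of $A\cap B$. Slide the edge of each $V_r$ along it. The resulting disks are framed, and their interiors miss $A\cup A^*$. The Norman trick turns them into a smooth Whitney system $V'\subset U(V)$, with $A$-arcs $\alpha_r'$ and with the $B$-arcs of~$V$. By Corollary~\ref{cor:handlebody}, $f(V,V')=1$.

The links defining $\theta(V,V')$ have one component for each relevant disk. Each component has self-linking number zero, since the edge was only slid. So each $l_{i,g}$ is twice a sum of linking numbers. Each $c_{i,g}$ vanishes because $\pi_2(U(V))$ is generated by $A$ and~$B$. Thus $V\sim V'$. The $B$-arcs are treated in the same way, using a parallel copy of $B_V$ in place of~$A^*$. Again the edges are only slid, and $\theta$ vanishes.

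\smallskip
\emph{Step 3: conclusion.}
By Lemma~\ref{lem:realize}, we can change $V_1$ alone so that $s(V_1,W_1)=0$ and $c(V_1,W_1)$ is unimodular. By Lemmas~\ref{lem:negligible} and~\ref{lem:DET}, the remaining pairs of points have disjoint Whitney disks $Z_2,\dots,Z_k$ which miss $V_1\cup W_1$. Then
\[
V\sim\{V_1,Z_2,\dots,Z_k\}\sim\{W_1,Z_2,\dots,Z_k\}\sim W,
\]
since consecutive systems share a disk.
\end{proof}

\section{Vanishing of the homomorphisms $\Theta_g$}\label{sec:vanishing}

The goal of this section is the following result.

\begin{theorem}\label{thm:independence}
If $M$ is admissible, then $h_V$ and $h_W$ are isotopic for any two Whitney systems of any sphere pair.
\end{theorem}

By Theorem~\ref{thm:formula}, it suffices to show $\mathcal K=0$. Let $E(g)=\Theta_g(1,0)$ and $T(g,c)=\Theta_g(0,c)$, and extend both additively from $g\in\pi$ to~$\Lambda$. We have $2E=0$ and $E(1)=T(1,c)=0$. Let
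\[
\mu\colon H\to\Lambda/\langle1,\,g-g^{-1}\rangle
\]
be Wall's reduced self-intersection invariant. It satisfies $\mu(x+y)=\mu(x)+\mu(y)+\lambda(x,y)$ and $\mu(\pm gx)=g\mu(x)g^{-1}$.

\subsection{Relations from loops of diffeomorphisms}

\begin{proposition}\label{prop:relations}
Let $x\in H$ be even and let $y\in H$ be odd. Then
\begin{align}
T(m,x)&=E(m)&&\text{for every $m\in\Lambda$ representing $\mu(x)$,}\label{eq:R1}\\
T(\lambda(x,y),y)&=-T(m,x)&&\text{for every $m\in\Lambda$ representing $\mu(y)$.}\label{eq:R2}
\end{align}
The first relation holds whether or not odd classes exist.
\end{proposition}

\begin{proof}
Let $A$ and $B$ be the standard spheres in $X=M\cs(S^2\times S^2)$. If $\{\psi_t\}$ is a loop of diffeomorphisms of $X$ based at the identity, then the loop $F=\{\psi_t(A)\}$ has trivial monodromy. By Section~\ref{subsec:cancel} and Theorem~\ref{thm:formula}, $\Theta(F)=0$.

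A loop of maps of $A$ fixing a point differs from the constant loop by an element of $\pi_3(X)$, its \emph{track}, and $\theta$ is additive in the track. Let $S\in\pi_2(X)$ have projection $\bar S\in H$, and write $\lambda(S,B)=\sum k_gg$. If the track is the composite $S\circ\eta$ with the Hopf map, then $L_{1,g}$ consists of Hopf fibers whose signed count is~$k_g$. Its self-linking number is $k_g^2$, and a disk spanning a fiber maps onto $S$ with degree~$\pm1$. So $\theta_{1,g}=(k_g,\varepsilon k_g\bar S)$ for a universal sign~$\varepsilon$. Up to sign, the Whitehead product $[S,S']$ is $(S+S')\circ\eta-S\circ\eta-S'\circ\eta$. Therefore
\begin{align}
\Theta(S\circ\eta)&=E(\lambda(S,B))+\varepsilon T(\lambda(S,B),\bar S),\label{eq:hopf}\\
\pm\Theta([S,S'])&=T(\lambda(S,B),\bar S')+T(\lambda(S',B),\bar S).\label{eq:whitehead}
\end{align}

For $z\in H$ and a representative $m$ of $\mu(z)$, the class $B+z-mA$ contains an embedded sphere which meets $A$ transversely once. To see this, represent $z$ away from $A\cup B$ by an immersed sphere whose double points, with suitably ordered sheets, add up to~$m$. Tube it to a parallel copy of $B$, and remove each double point by tubing into a parallel copy of~$A$. By changing the constant term of $m$, we can make the normal Euler number $0$ if $z$ is even, and $1$ if $z$ is odd. This change does not affect \eqref{eq:R1} or~\eqref{eq:R2}.

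For~\eqref{eq:R1}, let $S$ be such a sphere in the class $B+x-mA$. Write $\nu S=S^2\times D^2$, with $A\cap\nu S=*\times D^2$. Let $\omega\colon(D^2\times I,\partial)\to(SO(3),1)$ generate $\pi_3(SO(3))$, and define $\psi_t(p,w)=(\omega(w,t)p,w)$ on~$\nu S$. The track of $A$ is $\pm S\circ\eta$. Since $\lambda(S,B)=-m$, \eqref{eq:hopf} gives~\eqref{eq:R1}.

For~\eqref{eq:R2}, let $S'$ be such a sphere in the class $B+y-mA$. Then $X=X'\cs\CP^2$ with $S'=\CP^1$, where the sum is formed at a ball $D^4\subset X'$. The class $S=x-\lambda(x,y)A$ is orthogonal to $S'$, so it lies in $\pi_2(X')$. It is even, so it lifts to the frame bundle. Thus there is a family of embeddings of $D^4$ in $X'$, parametrized by $S^2$, whose centers sweep out~$S$. By isotopy extension, we obtain a loop of diffeomorphisms of $X'$ fixing $D^4$, and a null-homotopy of this loop in which $D^4$ moves through the given family. Extend the loop by the identity to a loop $\{\psi_t\}$ on~$X$. We take the basepoint outside its support.

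Tracks under $\{\psi_t\}$ define a homomorphism $\pi_2(X)\to\pi_3(X)$. Write $A=A'+S'$ with $A'\in\pi_2(X')$. The null-homotopy shows that the track of $A'$ is the boundary of an element of $\pi_4(X',X'\sm D^4)\cong\Lambda$. This element counts the passages of $A'$ through the center of $D^4$, so it equals $\pm\lambda(A',S)=0$. The sphere $S'$ is fixed pointwise while its whisker sweeps out $S$, so its track is $\pm[S,S']$. Thus the track of $A$ is $\pm[S,S']$. Since $\lambda(S,B)=-\lambda(x,y)$ and $\lambda(S',B)=-m$, \eqref{eq:whitehead} gives~\eqref{eq:R2}.
\end{proof}

\subsection{Solving the relations}

We call $(a,b)$ a \emph{dual pair} if $\lambda(a,b)=1$. The following lemma applies to $H$ and, taking the group to be trivial, to any nonzero unimodular lattice over~$\Z$.

\begin{lemma}\label{lem:forms}
\leavevmode
\begin{enumerate}
\item Suppose that all classes are even. Let $\tau\colon H\to\mathcal K$ be additive and $\pi$-invariant, and let $e\in\mathcal K$. If $\tau(a+b)=\tau(a-b)=e$ for every dual pair, then $\tau=0$ and $e=0$.
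\item If there is an odd class, then the odd unimodular classes generate~$H$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Fix a dual pair $(a,b)$. Then $2\tau(b)=0$. If $z\in a^\perp$, then $(a,b+z)$ is a dual pair, so $\tau(z)=0$. This applies to $z=a-\lambda(a,a)b$. The augmentation of $\lambda(a,a)$ is even, so $\tau(a)=0$. By symmetry, $\tau(b)=0$. Since $H=\Lambda b\oplus a^\perp$, the conclusion follows.

(2) There is a dual pair $(y,b)$ with $y$ odd. Indeed, if both members of a dual pair $(a,b)$ are even, then $b^\perp$ contains an odd class, which we add to~$a$. Now $H=\Lambda y\oplus b^\perp$. Let $z\in b^\perp$. If $z$ is even, then $y+z$ is odd and unimodular. If $z$ is odd, then $(1-\lambda(z,z))y+z$ is odd, and it is dual to $b+z-\lambda(z,y)b$.
\end{proof}

\begin{proposition}\label{prop:algebra}
If $M$ is admissible, then $T=0$ and $E=0$.
\end{proposition}

\begin{proof}
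We first claim that
\begin{equation}\label{eq:invariant}
T(g,kc)=T(g,c)\quad\text{for all $g,k\in\pi$ and $c\in H$.}
\end{equation}
If $\pi$ is abelian, this is~\eqref{eq:conj}. Otherwise there is an orthogonal splitting $H=H'\oplus(\Lambda\otimes Q)$, where $Q$ is a nonzero unimodular lattice on which $\mu$ vanishes. We will show that $T(g,-)$ vanishes on $Q$ and on the even classes of~$H'$, for all~$g$. This implies~\eqref{eq:invariant}, by \eqref{eq:conj} and the fact that $(k-1)c$ is always even.

Suppose that $Q$ is odd. Let $(y,b)$ be a dual pair in $Q$ with $y$ odd, and let $x=(g-1)b$. Then \eqref{eq:R2} with $m=0$ gives $T(g,y)=0$. By Lemma~\ref{lem:forms}(2) and~\eqref{eq:conj}, $T$ vanishes on $\Lambda\otimes Q$. For even $z\in H'$, \eqref{eq:R2} applied to $x$ and $y+z$ now gives $T(g,z)=0$.

Suppose that $Q$ is even. Let $(a,b)$ be a dual pair in~$Q$. We have $T(g,ga)=T(g,a)$ by~\eqref{eq:conj}. So \eqref{eq:R1} with $x=\pm ga+b$ and $m=\pm g$ gives $T(g,a\pm b)=E(g)$. By Lemma~\ref{lem:forms}(1), $E=0$ and $T$ vanishes on $Q$, hence on $\Lambda\otimes Q$. For even $z\in H'$, comparing \eqref{eq:R1} for $ga+b+z$ and for $z$ gives $T(g,z)=0$. This proves the claim.

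By \eqref{eq:conj} and~\eqref{eq:invariant}, both $T(-,c)$ and $E$ are invariant under conjugation. Suppose that all classes in $H$ are even. For a dual pair $(a,b)$, apply \eqref{eq:R1} to $x=\pm ga+b$ and subtract the case $g=1$. We obtain $T(g,a\pm b)=E(g)$, and Lemma~\ref{lem:forms}(1) completes the proof in this case.

Suppose that there is an odd class. Let $(y,b)$ be a dual pair with $y$ odd, and apply \eqref{eq:R2} to $x=(g-1)b$. The right side vanishes by~\eqref{eq:invariant}, so $T(g,y)=0$. By Lemma~\ref{lem:forms}(2), $T=0$. Now \eqref{eq:R1} says that $E$ vanishes on all representatives of $\mu(x)$ for even~$x$. Hence $E(\lambda(x,x'))=0$ for even $x$ and~$x'$. Taking $x=(g-1)y$ and $x'=(h^{-1}-1)b$ gives
\[
E(gh)=E(g)+E(h).
\]
Write $\lambda(y,y)=1+m+\bar m$, where $m$ represents $\mu(y)$. Then $\mu(y-gy)$ is represented by $m+gmg^{-1}-g(1+m+\bar m)$. Since $E$ restricts to a homomorphism on $\pi$ and $2E=0$, the value of $E$ on this element is~$E(g)$. As $y-gy$ is even, $E(g)=0$.
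\end{proof}

This completes the proof of Theorem~\ref{thm:independence}.

\section{Stable isotopy and pseudoisotopy}\label{sec:proofs}

Topological isotopies and pseudoisotopies do not come with Whitney systems. In this section, we explain how Theorem~\ref{thm:independence} applies to them nonetheless.

\subsection{Stable isotopy}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $A_0$ and $B$ be the standard dual systems in $X=M\cs n(S^2\times S^2)$. Let $A$ and $B'$ be transverse systems ambiently isotopic to $A_0$ and~$B$, respectively. As in the proof of the $s$-cobordism theorem \cite{FQ90,DET}, they have a Whitney system after some finger moves. Together with the finger moves, it defines a homeomorphism
\[
h(A,B')\colon X_{B'}\to X_A.
\]
By Theorem~\ref{thm:independence}, its isotopy class does not depend on the Whitney system. It does not depend on the finger moves either. Indeed, two sets of finger moves can be performed simultaneously, and a Whitney system for one set extends by the disks undoing the other. It follows that $h(A,B')$ is compatible with finger moves and Whitney moves.

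Suppose that $B'$ and $B''$ are transverse to $A$ and cobound a locally flat $R\cong\bigsqcup S^2\times I$. Make $R$ transverse to $A$ rel boundary. Then $A\cap R$ is a tame 1-manifold, and a neighborhood of $A\cup R$ has a smooth structure in which $A$ and $R$ are smooth. For a generic product structure on $R$, the isotopy from $B'$ to $B''$ consists of finger moves, Whitney moves, and ambient isotopies preserving~$A$. So $h(A,B')$ and $h(A,B'')$ agree under this isotopy.

Fix an open tubular neighborhood $O=B\times\mathbb R^2$. After surgery on $B$, every compact subset of $O$ lies in a union of 4-balls, since the surgery circles are null-homotopic. So a homeomorphism of $X_B$ compactly supported in $O_B$ is isotopic to the identity.

Now let $A$ be isotopic to $A_0$, but not necessarily transverse to~$B$. Move $B$ to a system $B'$ transverse to $A$ by an isotopy compactly supported in~$O$, and define
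\[
\hat h(A)\colon X_B\to X_{B'}\xrightarrow{h(A,B')}X_A.
\]
This is independent of the choices. For, given two choices of $B'$, take $B\times\{z\}$ with $|z|$ large, perturbed to be transverse to~$A$. It cobounds a product in $O$ with each of them, and the previous two paragraphs apply.

We claim that if $\psi$ is a homeomorphism of $X$ isotopic to the identity, then
\begin{equation}\label{eq:natural}
\hat h(\psi(A))=\psi_A\circ\hat h(A),
\end{equation}
where $\psi_A\colon X_A\to X_{\psi(A)}$ is induced by~$\psi$. By fragmentation \cite[Corollary~1.3]{EK71}, we may assume that the isotopy is compactly supported in $O$ or in $X\sm B$. In the first case, compute the two sides using $\psi(B')$ and~$B'$. In the second case, choose $B'$ so close to $B$ that the isotopy fixes it. Then $\psi$ induces a homeomorphism of $X_{B'}$ which is isotopic to the identity. In both cases, \eqref{eq:natural} follows from the naturality of $h(A,B')$ under homeomorphisms.

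Finally, suppose that $\psi=f\cs\id$ is isotopic to the identity. It fixes $A_0$, and $\hat h(A_0)$ identifies $\psi_{A_0}$ with~$f$. By~\eqref{eq:natural}, $f$ is isotopic to the identity.
\end{proof}

\subsection{Pseudoisotopy}

We use three known results. Here $M$ is smooth.
\begin{enumerate}
\item[(i)] Let $Y$ be a smooth 5-manifold with $H^3(Y,\partial Y;\Z_2)=0$. A homeomorphism of $Y$ which is the identity near $\partial Y$ can be moved to a diffeomorphism by an arbitrarily small isotopy rel boundary \cite[Essays~I and~IV]{KS77}.
\item[(ii)] For each $\epsilon>0$ there is $\delta>0$ such that a 5-dimensional $(\delta,1)$-connected $(\delta,h)$-cobordism over $M$ has an $\epsilon$-product structure, extending a given $\delta$-product structure along the boundary \cite{Qui82}, \cite[Chapter~7]{FQ90}. We also use the form in which this structure is constructed there. When the cobordism is smooth, it is obtained from a smooth decomposition into 2- and 3-handles by cancelling them along a locally flat Whitney system in the middle level.
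\item[(iii)] Hatcher and Wagoner define a homomorphism $\Sigma$ from smooth pseudoisotopies of $M$ to $\Wh_2(\pi)$, which is unchanged by stabilization. If $\Sigma$ vanishes on a pseudoisotopy, then it is given by a family of 2- and 3-handles without handle slides. Its top diffeomorphism is thus the monodromy of a smooth loop of spheres. See \cite[Chapter~VI]{HW73}, and \cite{Sin21,Gab22} for dimension four.
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We first reduce to the smooth case. By general position and uniqueness of neighborhoods of arcs, a pseudoisotopy can be isotoped, keeping its bottom fixed, to be the identity on $D^4\times I$ for a fixed ball $D^4\subset M$. It then extends over any connected sum formed at this ball.

Let $P=S^4$ if $\operatorname{ks}(M)=0$. Otherwise, let $P$ be the contractible 4-manifold bounded by the Poincar\'e sphere. For some $k$, the manifold $M_1=M\cs P\cs k(S^2\times S^2)$ is smoothable \cite[Section~8.6]{FQ90}, and it is admissible. Suppose that $f\cs\id$ is isotopic to the identity on~$M_1$. If $P\ne S^4$, glue in $-P$, recalling that the double of $P$ is~$S^4$. We see that $f$ is stably isotopic to the identity, so it is trivial by Theorem~\ref{thm:B}. Thus $\pi_0\Homeopi(M)$ is a quotient of a subgroup of $\pi_0\Homeopi(M_1)$, and we may assume that $M$ is smooth.

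Let $F$ be a topological pseudoisotopy from the identity to~$f$. We may assume that it is the identity near the bottom and the side. Extend it by $f\times\id$ to $M\times[0,\infty)$. By~(i), a small isotopy moves it to a diffeomorphism~$F'$. The region between $F'(M\times1)$ and $M\times2$ is a smooth $h$-cobordism. It is the image of $M\times[1,2]$ under a small homeomorphism, so (ii) applies to it. Add the smooth collar $F'(M\times[0,1])$. We obtain a smooth decomposition of $M\times[0,2]$ into 2- and 3-handles, and a locally flat Whitney system $W$ for its sphere pair, such that $h_W\colon M\to M$ is arbitrarily close to~$f$. Since $\Homeo(M)$ is locally contractible \cite{EK71}, $h_W$ is isotopic to~$f$.

Choose a flow line from bottom to top which misses the spheres and~$W$. After a smooth isotopy, it and the nearby flow lines are vertical. Stabilize along it with copies of $S^2\times S^2\times I$. Approximate $W$ by smooth framed immersed disks, and remove each double point by tubing the two sheets into the two spheres of a new summand. This gives a smooth Whitney system~$W'$. Cancelling the handles along $W'$ gives a smooth pseudoisotopy $G$ of some $M\cs r(S^2\times S^2)$, whose top is~$h_{W'}$. This manifold is admissible. So by Theorem~\ref{thm:independence}, the top of $G$ is topologically isotopic to $h_W\cs\id$, which is a stabilization of~$f$.

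Consider all pairs $([f],\Sigma(G))$, where $f\in\Homeopi(M)$ and $G$ is a smooth pseudoisotopy of a stabilization of $M$ whose top is topologically isotopic to a stabilization of~$f$. Any two such $G$ can be stabilized to the same manifold, so these pairs form a subgroup of $\pi_0\Homeopi(M)\times\Wh_2(\pi)$. We have shown that it projects onto the first factor. If $\Sigma(G)=0$, then the top of $G$ is topologically isotopic to the identity, by (iii) and Theorem~\ref{thm:independence}. Then $[f]=1$ by Theorem~\ref{thm:B}. So the subgroup injects into $\Wh_2(\pi)$, which proves the theorem.
\end{proof}

\subsection{Applications}

The group $\Wh_2$ vanishes for poly-$\Z$ groups \cite{Wal78} and for $\Z_2$ \cite{Dun75}. All of these groups are good \cite{FQ90}.

\begin{proof}[Proof of Corollary~\ref{cor:C}]
The module $\pi_2(M)$ is free of rank $b_2(M)$ and $\lambda$ is nonsingular. If $b_2(M)=0$, then $M\cong S^1\times S^3$ \cite[Section~10.7]{FQ90}. So $\lambda$ takes the value $1$, and $M$ is admissible. By Theorem~\ref{thm:A}, pseudoisotopy and isotopy coincide. Stong and Wang \cite{SW00} proved that homotopy and pseudoisotopy coincide, and that the stated data determine the pseudoisotopy class.
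\end{proof}

For $(S^1\times S^3)\cs\CP^2$, the isometries of $\lambda$ are the multiplications by $\pm g$ with $g\in\pi$. The factor $g$ can be removed by moving the basepoint. So the mapping class group is finite, as stated in the introduction.

\begin{proof}[Proof of Corollary~\ref{cor:D}]
The manifolds in (1) satisfy~(b). Those in (2) have fundamental group $\Z_2$, and they have a topological $S^2\times S^2$ summand by \cite{HK88}; see also \cite[Section~8.4]{Cha26}. In both cases Theorem~\ref{thm:A} applies.
\end{proof}

\begin{thebibliography}{GGHKP26}

\bibitem[BKKPR21]{DET}
S.~Behrens, B.~Kalm\'ar, M.~H. Kim, M.~Powell, and A.~Ray (eds.), \emph{The disc embedding theorem}, Oxford University Press, 2021.

\bibitem[BG19]{BG19}
R.~Budney and D.~Gabai, \emph{Knotted 3-balls in $S^4$}, arXiv:1912.09029.

\bibitem[BG25]{BG25}
R.~Budney and D.~Gabai, \emph{On the automorphism groups of hyperbolic manifolds}, Int. Math. Res. Not. IMRN (2025), no.~7, rnaf083.

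\bibitem[Cha26]{Cha26}
J.~C. Cha, \emph{Topological mapping class groups of non-simply connected 4-manifolds}, arXiv:2610.26400.

\bibitem[Dun75]{Dun75}
M.~J. Dunwoody, \emph{$K_2(\Z\pi)$ for $\pi$ a group of order two or three}, J. London Math. Soc. (2) \textbf{11} (1975), 481--490.

\bibitem[EK71]{EK71}
R.~D. Edwards and R.~C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. (2) \textbf{93} (1971), 63--88.

\bibitem[FQ90]{FQ90}
M.~H. Freedman and F.~Quinn, \emph{Topology of 4-manifolds}, Princeton University Press, 1990.

\bibitem[Gab22]{Gab22}
D.~Gabai, \emph{3-spheres in the 4-sphere and pseudo-isotopies of $S^1\times S^3$}, arXiv:2212.02004.

\bibitem[GGHKP26]{GGHKP}
D.~Gabai, D.~Gay, D.~Hartman, V.~Krushkal, and M.~Powell, \emph{Pseudo-isotopies of simply connected 4-manifolds}, Forum Math. Pi \textbf{14} (2026), e9.

\bibitem[GN25]{GN25}
D.~Galvin and I.~Nonino, \emph{Pseudo-isotopy versus isotopy for homeomorphisms of 4-manifolds}, arXiv:2506.11905.

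\bibitem[Gay21]{Gay21}
D.~Gay, \emph{Diffeomorphisms of the 4-sphere, Cerf theory and Montesinos twins}, arXiv:2102.12890.

\bibitem[HK88]{HK88}
I.~Hambleton and M.~Kreck, \emph{Smooth structures on algebraic surfaces with cyclic fundamental group}, Invent. Math. \textbf{91} (1988), 53--59.

\bibitem[HQ74]{HQ74}
A.~Hatcher and F.~Quinn, \emph{Bordism invariants of intersections of submanifolds}, Trans. Amer. Math. Soc. \textbf{200} (1974), 327--344.

\bibitem[HW73]{HW73}
A.~Hatcher and J.~Wagoner, \emph{Pseudo-isotopies of compact manifolds}, Ast\'erisque \textbf{6} (1973).

\bibitem[KS77]{KS77}
R.~C. Kirby and L.~C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, Princeton University Press, 1977.

\bibitem[Kos24]{Kos24}
D.~Kosanovi\'c, \emph{Diffeomorphisms of 4-manifolds from graspers}, arXiv:2405.05822.

\bibitem[KT24]{KT24}
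D.~Kosanovi\'c and P.~Teichner, \emph{A new approach to light bulb tricks: disks in 4-manifolds}, Duke Math. J. \textbf{173} (2024), 673--721.

\bibitem[LXZ26]{LXZ26}
J.~Lin, Y.~Xie, and B.~Zhang, \emph{Pseudo-isotopies of 3-manifolds with infinite fundamental groups}, arXiv:2602.09454.

\bibitem[OP25]{OP25}
P.~Orson and M.~Powell, \emph{Mapping class groups of simply connected 4-manifolds with boundary}, J. Differential Geom. \textbf{131} (2025), 199--275.

\bibitem[Per86]{Per86}
B.~Perron, \emph{Pseudo-isotopies et isotopies en dimension quatre dans la cat\'egorie topologique}, Topology \textbf{25} (1986), 381--397.

\bibitem[Qui82]{Qui82}
F.~Quinn, \emph{Ends of maps. III. Dimensions 4 and 5}, J. Differential Geom. \textbf{17} (1982), 503--521.

\bibitem[Qui86]{Qui86}
F.~Quinn, \emph{Isotopy of 4-manifolds}, J. Differential Geom. \textbf{24} (1986), 343--372.

\bibitem[Sin21]{Sin21}
O.~Singh, \emph{Pseudo-isotopies and diffeomorphisms of 4-manifolds}, arXiv:2111.15658.

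\bibitem[SW00]{SW00}
R.~Stong and Z.~Wang, \emph{Self-homeomorphisms of 4-manifolds with fundamental group $\Z$}, Topology Appl. \textbf{106} (2000), 49--56.

\bibitem[Wal78]{Wal78}
F.~Waldhausen, \emph{Algebraic $K$-theory of generalized free products}, Ann. of Math. (2) \textbf{108} (1978), 135--256.

\end{thebibliography}

\end{document}
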